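\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hd}{\widehat{d}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\vol}{vol}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Quadratic Curvature Decay and Dimension at Infinity]
{Manifolds with Small Quadratic Curvature Decay and their Dimension at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a complete Riemannian manifold has quadratic curvature decay,
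with a constant that is small in terms of the dimension alone, then each end is
a topological product or is at most two-dimensional on the large scale. In the
asymptotically flat case this answers a question of Petrunin and Tuschmann. We
also show that for one-ended manifolds, the critical order of volume growth for
finite topological type is three in every dimension $n\ge 4$.
\end{abstract}
\maketitle

\section{Introduction} \label{intro}

Throughout the paper $(M,g)$ is a complete connected noncompact Riemannian
manifold of dimension $n\ge 3$. We write $\rho$ for the distance from a
basepoint $\star$, $B(x,r)$ for a distance ball, and $|K|(x)$ for the largest
absolute value of a sectional curvature at $x$. The asymptotic curvature of $M$
is the scale-invariant number
\begin{equation}
A(M)=\limsup_{x\to\infty}\ \rho(x)^2\,|K|(x),
\end{equation}
and $M$ is asymptotically flat if $A(M)=0$. An end of $M$ is tame if it has a
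collar, meaning a neighborhood diffeomorphic to $[0,\infty)\times N$ with $N$
closed.

Every open manifold has a complete metric with $A(M)<\infty$
\cite[p.~96]{Gromov}, \cite[Lemma 2.1]{LottShen}. At the other extreme, a
curvature decay which is faster than quadratic gives finite topological type
\cite{Abresch} and a unique tangent cone at infinity \cite{Kasue}; see
\cite{ChenLi} for finer results. In between lies the question of what happens
when $A(M)$ is small or zero. For surfaces there is no restriction at all
\cite{Abresch}, \cite[Theorem 2]{Lott}, and products with flat tori give
examples of infinite topological type in every dimension.

There are two basic positive results. Lott proved that $M$ has finite
topological type if $A(M)$ is small, $M$ is noncollapsed at infinity, and $M$
has either pinched Euclidean volume growth or a large-scale convexity property
\cite{Lott}. Petrunin and Tuschmann allowed collapsing, and described the
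asymptotically flat manifolds which are assumed to have a unique tangent cone at
infinity that is a metric cone \cite{PT}. They observed that all known examples
without such a cone look two-dimensional from far away. As a step toward a
general classification, they asked whether a blowdown $(Y,o)$ of an
asymptotically flat manifold, with $\dim Y\ge3$ and $Y-o$ connected, has to be a
cone \cite[Section 3, Question 1]{PT}.

In this paper we show that two-dimensionality is the only way in which an end
can fail to be tame. We make no assumption on volume, convexity or cone
structure. To measure dimension we use the Hausdorff content
$\cH^3_\infty(S)=\inf\sum_a(\diam S_a)^3$, where the infimum is over all
countable covers of $S$.

\begin{definition}
The thickness of $M$ at $x\ne\star$ is
\begin{equation}
\theta(x)=\rho(x)^{-3}\ \cH^3_\infty\big(B(x,\rho(x)/10)\big)\in(0,1).
\end{equation}
An end is thin if $\theta(x)\to0$ as $x$ tends to the end. Otherwise it is thick.
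\end{definition}

For example, the end of $\R^k\times T^{n-k}$ is thick exactly when $k\ge3$.

\begin{theorem} \label{thm1}
For each $n\ge3$ there is an $\epsilon(n)>0$ such that if $A(M)<\epsilon(n)$
then\\
1. Every thick end of $M$ is tame, and its cross-section has a virtually
nilpotent fundamental group.\\
2. For every $c>0$, the set $\{\theta\ge c\}$ is contained in the union of a
compact set and the collars of finitely many thick ends.
\end{theorem}

The proof shows that on all large scales, a thick end is modeled on a quotient
of $(\R^k-0)\times\R^{n-k}$ in which the second factor is collapsed, for some
$k\ge3$. The theorem gives obstructions to small asymptotic curvature that need
no side conditions, such as the following.

\begin{corollary} \label{cor1}
Let $N$ be a closed connected oriented manifold of dimension at least three with
positive simplicial volume, and let $N'$ be any connected open manifold. Then
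every complete metric on $N\times N'$ has $A\ge\epsilon(n)$, where
$n=\dim(N\times N')$.
\end{corollary}

Next, we give a positive answer to the question of Petrunin and Tuschmann.

\begin{theorem} \label{thm2}
Suppose that $A(M)=0$. Then each thick end has a unique tangent cone at
infinity. It is $\R^k/H$, where $3\le k\le n$ and $H\subset O(k)$ is a closed
subgroup with abelian identity component.

Let $(Y,o)$ be a pointed Gromov--Hausdorff limit of $(M,r_i^{-2}g,\star)$, with
$r_i\to\infty$. If a component of $Y-o$ has dimension at least three then its
closure is the tangent cone of a thick end, with vertex $o$. If in addition
$Y-o$ is connected then $M$ has finite topological type, and
$(M,r^{-2}g,\star)$ converges to $(Y,o)$ as $r\to\infty$.
\end{theorem}

In the last case the classification of simply connected ends in \cite{PT},
completed by Li and Sun \cite{LiSun}, applies to $M$.

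We then return to the volume growth conditions of \cite{Lott}. For a one-ended
manifold, much less than Euclidean growth is needed.

\begin{theorem} \label{thm3}
For each $n\ge4$ and $\delta>0$ there is an $\epsilon(n,\delta)>0$ such that if
$M$ has one end, $A(M)<\epsilon(n,\delta)$ and
\begin{equation} \label{growth}
\limsup_{r\to\infty}\ r^{-3-\delta}\vol B(\star,r)>0
\end{equation}
then $M$ is diffeomorphic to the interior of a compact manifold-with-boundary.
\end{theorem}

Finally, the exponent three is sharp, although the product examples above would
suggest the exponent two.

\begin{theorem} \label{thm4}
For each $n\ge4$ there is a one-ended asymptotically flat $n$-manifold with
infinite first Betti number and
$\liminf_{r\to\infty}r^{-3}\vol B(\star,r)>0$.
\end{theorem}

We do not classify thin ends. In particular we do not settle
\cite[Question 2]{PT}, which asks whether a manifold with small $A(M)$ has an
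asymptotically flat metric.

Here is the idea of the proof of Theorem \ref{thm1}. Moving toward $\star$ along
minimal geodesics almost expands rescaled distances. Hence the packing numbers
of rescaled annuli are almost nonincreasing in the radius, whatever the amount
of collapsing. They drop by a definite amount wherever $M$ is not almost
conical. The small errors could still add up over infinitely many scales, as
they do for surfaces. To prevent this we count points with the weight
$\theta^\alpha$, for a small $\alpha>0$. Along a conical region with $k\le2$ the
weight decays, which absorbs the errors. Along a conical region with $k\ge3$ we
show that the errors do not add up, however long the region is. It follows that
the nonconical regions have finite total weight.

Li and Zhang recently proved that Ricci-flat $4$-manifolds with quadratic
curvature decay have unique tangent cones at infinity \cite{LiZhang}. Their
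proof relies on the Einstein equation. It contains counterparts of our Lemmas
\ref{packfreeze} and \ref{thickfreeze}, namely a use of the discreteness of the
possible cones and a uniform bound on the collapsing fibers along a rotation
axis. The role of the circles that fix the axes goes back to \cite{LiSun}.

The paper is organized as follows. Section \ref{limits} describes the limit
spaces and identifies the conical ones. Theorem \ref{thm1} and Corollary
\ref{cor1} are proved in Section \ref{pf1}. Theorems \ref{thm2}, \ref{thm3} and
\ref{thm4} are proved in Sections \ref{pf2}, \ref{pf3} and \ref{pf4}.

\section{Limit spaces} \label{limits}

Suppose that $A(M)<\epsilon$, with $\epsilon$ small. The positive root of
$a(a-1)=\epsilon$ is less than $1+\epsilon$. Hence Riccati comparison along
minimal geodesics from $\star$ gives $\Hess\rho\le(1+2\epsilon)\rho^{-1}(g-d\rho^2)$
outside a compact set, in the barrier sense. After shrinking the metric by a
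constant factor, we have
\begin{equation} \label{normal}
|K|\le\epsilon\rho^{-2}\quad\text{and}\quad
\Hess(\rho^2/2)\le(1+2\epsilon)\,g\qquad\text{on }\{\rho\ge\epsilon\}.
\end{equation}
We call $M$ an \emph{$\epsilon$-manifold} if (\ref{normal}) holds. Further
shrinking preserves this condition.

A unit speed curve $c$ is \emph{radial} if $\rho(c(t))=t$. Then
$s\mapsto c(e^st)$ is a gradient curve of $\rho^2/2$. The first variation formula
gives the usual estimate for gradient curves of a semiconcave function
\cite{Petrunin}: if $c$ and $c'$ are radial and $t,\lambda\ge1$ then
\begin{equation} \label{lip}
d\big(c(\lambda t),c'(\lambda t')\big)\le
\lambda^{1+2\epsilon}\,d\big(c(t),c'(t')\big),
\end{equation}
provided that the right side is at most $\lambda t/2$.

Let $\hd$ be the distance function of $\rho^{-2}g$ on $M-\star$, with balls
$\widehat B$. The same estimate, applied to $d(x,\cdot)^2/2$, gives a
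$25$-Lipschitz map from a subset of $B(x,\rho(x)/20)$ onto $B(x,\rho(x)/4)$. So
these two balls have comparable contents, and
\begin{equation} \label{harnack}
\theta(y)\le C(n)\,\theta(x)\qquad
\text{if }\hd(x,y)\le1\text{ and }\rho(x)\ge10\epsilon.
\end{equation}

Let $\lambda\ge3$ be a number that will be fixed after Lemma \ref{decay}. Put
\[
A_j=\{\lambda^j\le\rho<\lambda^{j+1}\}.
\]
For each $x$ choose a radial curve $c$ ending at $x$, and put
$\Psi(x)=c(\rho(x)/\lambda)$. For $S\subset A_j$, put
$S^+=\Psi^{-1}(S)\subset A_{j+1}$.

A \emph{test sequence} consists of $\epsilon_i$-manifolds $M_i$ with
$\epsilon_i\to0$, and points $x_i\in M_i$ with $\rho(x_i)\ge1$. Rescale by powers
of $\lambda$ so that $x_i\in A_0$. A subsequence of $(M_i-\star,\hd,x_i)$
converges to a proper length space $X$. It inherits the function $\rho>0$ and a
length metric $d$, which is locally the limit of the metrics $d$.

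We use Fukaya's description of such limits \cite{Fukaya88}; see also
\cite[Section 5]{Lott07}. Pull the metric of $M_i$ back to tangent balls by the
exponential maps. After passing to a subsequence, these balls converge in $C^1$
to Euclidean balls. The \emph{transition maps}, that is, the local isometries
between the balls which cover the identity of $M_i$, converge in $C^2$ to a
closed pseudogroup of Euclidean motions. Its Lie algebra is nilpotent and its
orbit space is $X$.

It is convenient to develop the pseudogroup. Consider the germs of isometries
from $\R^n$ into the limit balls, modulo the pseudogroup, with the sheaf
topology. This space is Hausdorff, as transition maps extend to balls of a
definite size. Let $\tX$ be a component, let $D:\tX\to\R^n$ be the source map,
and let $G$ be the group of Euclidean motions that preserve $\tX$. Then\\
1. $\tX$ is a flat manifold, $D$ is a $G$-equivariant local isometry, $G$ is a
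closed group of isometries of $\tX$, and $X=\tX/G$.\\
2. The metric $\rho^{-2}g$ on $\tX$ is complete.\\
3. Each ball $B(y,\rho(y)/2)\subset\tX$ is Euclidean. It is the domain of local
diffeomorphisms into the $M_i$, which we call \emph{charts}, such that the
pulled-back metrics converge in $C^1$ to the flat one. The limits of transition
maps between charts are the restrictions of the elements of $G$.

On $\tX$ we have $\Hess(\rho^2/2)\le g$. Every point of $\tX$ or $X$ is the
endpoint of a radial curve defined on $(0,t]$, and (\ref{lip}) holds in both
spaces with $\epsilon=0$, for all $t>0$. Radial curves in $\tX$ are straight,
and $\rho$ is differentiable at their interior points.

The Lie algebra $\fg$ of $G$ has a simple form. Its linear parts make up a
nilpotent, hence abelian, subalgebra of $\mathfrak{so}(n)$. Write
$\R^n=\C^l\oplus W$, where they vanish on $W$ and rotate each coordinate $z_a$ of
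$\C^l$ with a nonzero weight. Choose $\xi\in\fg$ whose linear part is invertible
on $\C^l$, and choose the origin so that the translational part of $\xi$ is in
$W$. As $\mathrm{ad}\,\xi$ is nilpotent, all translational parts are in $W$. Thus
\begin{equation} \label{alg}
\fg\subset\ft^l\oplus W,
\end{equation}
where $\ft^l$ consists of the rotations of the coordinates $z_a$. In particular
$\fg$ is abelian, and $X$ has dimension $m=n-\dim\fg$. Locally $X$ is an
Alexandrov space. Its regular part, formed by the principal orbits, is an open
convex Riemannian manifold of full $\cH^m$-measure.

The measures $\vol/\vol B(x_i,\rho(x_i)/10)$ subconverge to a measure $\nu$ on
$X$. For a suitable Haar measure on $G$ and all $\varphi\in C_c(\tX)$,
\begin{equation} \label{weil}
\int_{\tX}\varphi\,d\!\vol=\int_X\int_G\varphi(\gamma y)\,d\gamma\,d\nu(y);
\end{equation}
compare \cite{Fukaya87b}. Indeed, in a chart of $M_i$ the corresponding formula
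holds with a sum over transition maps, and the renormalized counting measures on
the transition maps subconverge to an invariant measure.

We will smooth functions in the following way. Fix a cutoff function $\psi\ge0$
supported in $[0,1]$ and equal to $1$ near $0$, and a small $\sigma>0$. Let
$\cS h(x)$ be the average of $h$ over the tangent ball at $x$, using the
pulled-back metric and the weight $\psi\big(d(x,y)/\sigma\rho(y)\big)$. Then
$\cS h$ is smooth. The same formula defines $\cS$ on $\tX$. By Hessian
comparison, if $h_i\to h$ uniformly in charts then $\cS h_i\to\cS h$ in $C^2$.
Letting $\sigma\to0$ slowly, we see that if $\rho$ is smooth on $\tX$ then it is
a $C^2$-limit of smooth functions on the $M_i$.

\begin{lemma} \label{dim}
If $\dim X\le2$ then $\theta(x_i)\to0$. If $\dim X\ge3$ then
$\liminf\theta(x_i)>0$.
\end{lemma}
\begin{proof}
In the first case compact subsets of $X$ have content zero, and finite open
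covers can be transplanted to $M_i$. In the second case, transplant and smooth
three coordinate functions near a regular point. This gives uniformly Lipschitz
maps to $\R^3$ that converge in charts to a submersion. Their images contain a
fixed ball.
\end{proof}

For $B\subset X$, let $B^+$ be the set of points $c(\lambda t)$ with $c$ radial
and $c(t)\in B$. We say that $X$ is \emph{lossless} if
$\cH^m(B^+)\ge\lambda^m\cH^m(B)$ for every $j$ and every closed ball
$B\subset\{\lambda^j<\rho<\lambda^{j+1}\}$ of radius at most $\lambda^j/10$. The
next lemma is a version of the Key Lemma of \cite{PT} in which a cone structure
is not assumed.

\begin{lemma} \label{rigid}
If $X$ is lossless then $\rho$ is smooth on $\tX$, and
$\Phi(c(t))=c(\lambda t)$ defines a homothety of $X$. In suitable coordinates,
either\\
(i) $\rho=d(D(\cdot),V)$, where $V$ is a linear subspace of codimension $k\ge1$
whose translations belong to $\fg$, or\\
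(ii) $\rho=|z_a|-R$ for some index $a$ and some $R>0$.
\end{lemma}
\begin{proof}
By (\ref{lip}), $\Phi$ is well-defined and locally $\lambda$-Lipschitz on a
closed subset of $X$. By hypothesis this subset has full measure, so it is all
of $X$. Hence each point of $\tX$ lies on a radial curve $c$ defined on
$(0,\infty)$. For large $t$, the function $t-|D(\cdot)-D(c(t))|$ supports $\rho$
from below near this point. Letting $t\to\infty$, we see that $\rho$ is locally
convex. So $f=\rho^2/2$ is $C^{1,1}$, with $0\le\Hess f\le I$.

On $\tX$, the map $\Phi$ is the flow of $\nabla f$ for time $\log\lambda$. It is
an equivariant locally bi-Lipschitz homeomorphism, with
$d\Phi=I+(\lambda-1)\Hess f$ almost everywhere. On the regular part of $X$ it is
locally $\lambda$-Lipschitz and multiplies volume by $\lambda^m$. So its
differential there is $\lambda$ times an isometry almost everywhere, and it is a
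homothety of $X$. It follows that almost everywhere on $\tX$, $\Hess f$ is the
identity on the vectors orthogonal to the orbits.

Consider the equivariant map $\Pi=D-\nabla f:\tX\to\R^n$, for which
$\rho=|D-\Pi|$. At almost every $x$, the operator $d\Pi=I-\Hess f$ is symmetric,
lies between $0$ and $I$, and vanishes on $(\fg\cdot x)^\perp$. By equivariance
and symmetry,
\begin{equation} \label{image}
\operatorname{Im}d\Pi_x=\fg\cdot\Pi(x)\subset\fg\cdot x.
\end{equation}
In particular, the modulus of each complex coordinate $\Pi_a$ is constant.

Suppose first that all $\Pi_a$ vanish. Then $\fg\cdot\Pi(x)$ is a fixed subspace
$V\subset W$. After moving the origin, $\Pi$ takes values in $V$. By
(\ref{image}), $V\subset\fg\cdot x$ for almost all $x$. Taking $x$ with all
$z_a\ne0$ shows that the translations of $V$ are in $\fg$. Also
$D-\Pi=\nabla f$ is orthogonal to $V$. This is case (i).

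Now suppose that $|\Pi_a|=R>0$. The vector $z_a$ is orthogonal to $\fg\cdot x$,
and hence to $\fg\cdot\Pi(x)$. So $\Pi_a=\pm Rz_a/|z_a|$ where $z_a\ne0$.
Evaluating $0\le d\Pi\le I$ on $iz_a$ shows that the sign is positive and that
$|z_a|\ge R$. As $D$ is open, $|z_a|>R$ everywhere. Starting from any point, move
along the straight line on which $|z_a|$ decreases while $\arg z_a$ and the other
coordinates are fixed. These lines are orthogonal to the orbits, so $\Pi$ is
constant on each, and $\rho^2=(|z_a|-R)^2+b^2$ with $b$ constant. If $b\ne0$
then by completeness the line would reach $|z_a|=R$. Hence $b=0$, which is case
(ii).
\end{proof}

We call $X$ \emph{round of rank $k$} if (i) holds with $k\ge3$. In this case
$D:\tX\to\R^n-V$ is a covering, by completeness, and hence is an isometry. Then
$G/V$ is compact and $X=(\R^k-0)/H$, where $H$ is the image of $G$ in
$O(V^\perp)=O(k)$. The space $(X,\hd)$ is the cylinder $\R\times S^{k-1}/H$. We
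call the other lossless limits \emph{planar}. In a planar limit, $\rho$ is
locally a function of two Euclidean coordinates.

\begin{lemma} \label{decay}
There is a $C(n)$, independent of $\lambda$, such that if $X$ is planar then
$\theta(x_i)\le C(n)\lambda^{-1}\theta(\Psi x_i)$ for large $i$.
\end{lemma}
\begin{proof}
We use the covering argument of Douady and Oesterl\'e \cite{DO}. Rescale so that
$\rho(\Psi x_i)=1$. Choose smooth functions $f_i\to\rho^2/2$ in $C^2$, and let
$\Phi_i$ be the flow of $\nabla f_i$ for time $\log\lambda$. In charts,
$\Phi_i\to\Phi$ in $C^1$. As $\Phi$ is a homothety of $X$, the image of
$B(\Psi x_i,1/15)$ under $\Phi_i$ contains $B(x_i,\lambda/20)$ for large $i$.

In a chart, $\Phi$ is the product of a $\lambda$-Lipschitz map of a plane domain
with the identity of $\R^{n-2}$, and the Lipschitz constant of $\Phi_i-\Phi$
tends to zero. So for large $i$, and for all $a$ at once, $\Phi_i$ sends a
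subset of $B(\Psi x_i,1/15)$ of diameter $a$ into a union of $C(n)\lambda^2$ sets
of diameter at most $a$. Thus it multiplies content by at most $C(n)\lambda^2$,
while $\rho^3$ is multiplied by $\lambda^3$.
\end{proof}

From now on we fix $\lambda=\lambda(n)\ge3$ so that $C(n)\lambda^{-1}\le1/2$.

\section{Proof of Theorem 1} \label{pf1}

Put $\Delta=\log\lambda+4$. Fix a small $\delta_0=\delta_0(n)$ and then a much
smaller $\sigma$, and put $u=\cS\rho$. The remaining parameters $q$, $\beta$,
$\alpha$ and $\epsilon$ will be chosen in that order. Constants $C_q$ depend only
on $n$ and $q$.

We call a point $x$ of an $\epsilon$-manifold \emph{round} if for some $k\ge3$,
the following hold on $\widehat B(x,100\Delta)$ up to errors less than
$\delta_0$:\\
1. $u/\rho=1$, $|\nabla u|=1$, and $\Hess(u^2/2)$ is an orthogonal projection of
rank $k$.\\
2. In the Gromov--Hausdorff sense, the ball is a ball in a cylinder
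$\R\times S^{k-1}/H$, with $\log\rho$ as the first coordinate.

In a round limit $\cS\rho$ is a constant multiple of $\rho$, by symmetry, and
the constant is $1+O(\sigma)$. So if a test sequence has a round limit then
$x_i$ is round for large $i$. In a planar limit, the Hessian of $(\cS\rho)^2$ has
rank at most two. So in that case there is no round point within $\hd$-distance
$50\Delta$ of $x_i$, for large $i$.

A \emph{block} is a nonempty subset of some $A_j$ that has $\hd$-diameter at most
$\Delta$ and $\hd$-distance more than $10\Delta$ from the rest of $A_j$. Two
blocks are equal or disjoint. If $x\in A_j$ is round then
$\widehat B(x,50\Delta)$ meets $A_{j-1}$, $A_j$ and $A_{j+1}$ in three blocks,
each obtained from the one before by the operation $S\mapsto S^+$.

Suppose that consecutive blocks $\cC,\cC^+,\cC^{++},\ldots$ all contain round
points. Then $u$ is a proper submersion on a neighborhood of their union, which
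is therefore the product of an interval and a closed manifold. Pushing short
paths along $\nabla u$ shows that the level set $\{u=r\}$ is connected, with
intrinsic diameter at most $C(n)r$. By the Gauss equation, its sectional
curvature is at least $-C(n)(\delta_0+\epsilon)r^{-2}$. A closed manifold with
$K\cdot\diam^2$ above a negative dimensional constant has a virtually nilpotent
fundamental group \cite{FY}. Hence
\begin{equation} \label{collar}
\begin{minipage}{0.8\textwidth}
an infinite sequence of consecutive blocks containing round points defines a
tame end with virtually nilpotent fundamental group.
\end{minipage}
\end{equation}

We now quantify the failure to be conical. A subset of $A_j$ is
\emph{$\eta$-separated} if its points have mutual distances $d\ge\eta\lambda^j$.
Let $N_\eta(S)$ be the largest cardinality of an $\eta$-separated subset of $S$.
For an integer $q\ge\max(200,10\Delta)$, put $I_q=[1/q,1/100]$.

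\begin{definition}
A point $x\in A_j$ is $q$-lossy if for some $a\le1/10$, the inequality
\begin{equation} \label{lossy}
N_\eta\big(B(x,(a-\eta)\lambda^j)\cap A_j\big)>
N_\eta\big((B(x,a\lambda^j)\cap A_j)^+\big)
\end{equation}
holds for a set of $\eta\in I_q$ of measure at least $1/q$. A point is $q$-quiet
if there is no $q$-lossy point within $\hd$-distance $q$ of it.
\end{definition}

Note that a $q$-lossy point is $q'$-lossy for all $q'\ge q$.

\begin{lemma} \label{quiet}
If the points $x_i$ of a test sequence are $q_i$-quiet, with $q_i\to\infty$, then
every limit $X$ is lossless.
\end{lemma}
\begin{proof}
There is a constant $b_m>0$ such that for compact sets $S$ and open sets $O$ in
the annulus $A_0$ of $X$,
\[
\limsup_{\eta\to0}\eta^mN_\eta(S)\le b_m\cH^m(S),\qquad
\liminf_{\eta\to0}\eta^mN_\eta(O)\ge b_m\cH^m(O).
\]
In $\R^m$ this is the existence of the packing density. It passes to the regular
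part of $X$ through almost isometric charts. A small neighborhood of the singular
set contributes little, since it has small measure and $\eta$-balls have measure
at least a constant times $\eta^m$. The other annuli are handled by rescaling.

Suppose that $B=\overline{B(y,a\lambda^j)}$ violates the lossless condition. Then
there are $a'<a$ and $\eta'<\eta''<\min(a-a',1/100)$ with
\[
N_{\eta''}\big(B(y,a'\lambda^j)\big)>N_{\eta'}(B^+).
\]
Let $y_i\to y$. All limit points of the sets $(B(y_i,a\lambda^j)\cap A_j)^+$ lie
in $B^+$. Hence for large $i$, (\ref{lossy}) holds at $y_i$ for all
$\eta\in[\eta',(\eta'+\eta'')/2]$. So the $y_i$ are $q$-lossy for a fixed $q$,
which is a contradiction.
\end{proof}

Call $x$ \emph{thinning} if $\theta(\Psi x)\ge2\theta(x)$ and there is no round
point within $\hd$-distance $50\Delta$ of $x$. By Lemmas \ref{rigid},
\ref{decay} and \ref{quiet}, for $q$ large and $\epsilon$ small,
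\begin{equation} \label{dich}
\text{every $q$-quiet point with $\rho\ge1$ is round or thinning.}
\end{equation}

Given $\alpha\in(0,1)$, put $w=\theta^\alpha$. For $S\subset A_j$, let
$P_\eta(S)$ be the supremum of $\sum_{y\in E}w(y)$ over the $\eta$-separated
subsets $E\subset S$. Put
\[
P(S)=\int_{I_q}P_\eta(S)\,d\eta,\qquad p(S)=\int_{I_q}N_\eta(S)\,d\eta.
\]
These are additive on subsets at distance at least $\lambda^j/2$ from each other.

\begin{lemma} \label{step}
Let $Z\subset A_j$, $j\ge0$, have distance at least $\lambda^j/2$ from $A_j-Z$.
Let $\Lambda\subset Z$ be a $\frac12$-separated set of $q$-lossy points, and put
$Z'=\{y\in Z^+:\theta(\Psi y)<2\theta(y)\}$. If $\epsilon$ is small in terms of
$q$ then
\begin{equation} \label{step0}
p(Z^+)\le(1+C_q\epsilon)\big(p(Z)-\#\Lambda/q\big).
\end{equation}
If $\alpha$ is small in terms of $q$, and $\epsilon$ is small in terms of $q$ and
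$\alpha$, then
\begin{equation} \label{step1}
P(Z^+)\le P(Z)-\frac1{2q}\sum_{x\in\Lambda}w(x)+C(n)\,\alpha\,P(Z').
\end{equation}
\end{lemma}
\begin{proof}
Put $\kappa=\lambda^{2\epsilon}$. By volume comparison, a $1/q$-separated set is
a union of $C_q$ sets that are $1/100$-separated. So $P_{1/q}\le C_qP$, and a
change of variable gives
\begin{equation} \label{shift}
P(Z^+)\le(1+C_q\epsilon)\int_{I_q}P_{\kappa\eta}(Z^+)\,d\eta.
\end{equation}

Let $E\subset Z^+$ be $\kappa\eta$-separated. By (\ref{lip}), $\Psi$ maps $E$
bijectively to an $\eta$-separated subset of $Z$. For each $x\in\Lambda$ at which
(\ref{lossy}) holds for this $\eta$, remove the points of $\Psi(E)$ that lie in
$B(x,a\lambda^j)$. In their place insert an $\eta$-separated subset of
$B(x,(a-\eta)\lambda^j)\cap A_j$ having one more point. The result is still an
$\eta$-separated subset of $Z$. Each exchange involves at most $C_q$ points,
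whose weights are $(1+O(\alpha))w(x)$ by (\ref{harnack}). So for small $\alpha$
it gains at least $w(x)/2$, and
\[
\sum_{y\in E}w(\Psi y)\le P_\eta(Z)-\frac12\sum_xw(x),
\]
where the last sum is over the points at which an exchange was made.

Take $\epsilon$ so small that $1+C_q\epsilon\le2^\alpha$. Then
$(1+C_q\epsilon)w(y)\le w(\Psi y)$ for $y\notin Z'$. For $y\in Z'$,
(\ref{harnack}) gives $(1+C_q\epsilon)w(y)\le w(\Psi y)+C(n)\alpha w(y)$. Sum
over $E$, take the supremum over $E$, and use (\ref{shift}). This proves
(\ref{step1}). The same exchange with $w=1$ proves (\ref{step0}).
\end{proof}

A \emph{neck} is a block in some $A_j$, $j\ge0$, containing a point that is both
round and $q$-quiet. A neck contains no $q$-lossy points. A \emph{chain} is a
sequence of necks $\cC_a,\ldots,\cC_b$ with $\cC_{j+1}=\cC_j^+$. The next two
lemmas say that errors do not accumulate along a chain.

\begin{lemma} \label{packfreeze}
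Given $q$ and $\beta>0$, if $\epsilon$ is small then every chain satisfies
$p(\cC_b^+)\le p(\cC_a)+\beta$.
\end{lemma}
\begin{proof}
On blocks, $p$ is bounded by $C_q$. It is continuous under Gromov--Hausdorff
convergence, because $N_\eta$ converges for all but countably many $\eta$. Let
$\Sigma\subset\R$ be the set of its values on the annuli $A_0$ of the cones
$\R^k/H$, with $k\le n$ and $H\subset O(k)$ closed. The closed subgroups of
$O(k)$ form a compact set in the Hausdorff topology, and they fall into countably
many conjugacy classes \cite{Palais}. So $\Sigma$ is compact and countable.

Suppose that the lemma fails along a sequence $\epsilon_i\to0$. After passing to
a subsequence, there is a fixed compact interval $J$ of positive length, disjoint
from $\Sigma$, that lies between $p(\cC_a)$ and $p(\cC_b^+)$. By (\ref{step0}),
$p$ increases by at most $C_q\epsilon_i$ at each step. Starting after the last
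neck with $p<\min J$, we find $T_i$ consecutive necks with $p\in J$, where
$T_i\to\infty$ and $T_i\epsilon_i\to0$.

Fix any $q'$, and apply (\ref{step0}) to these blocks with $q'$ in place of $q$.
It shows that the number of them that contain a $q'$-lossy point is bounded
independently of $i$. A diagonal argument gives points $x_i$ in these necks that
are $q_i'$-quiet, with $q_i'\to\infty$. Their limit is lossless. It is not
planar, as there are round points near $x_i$. So it is round, and $J$ meets
$\Sigma$. This is a contradiction.
\end{proof}

\begin{lemma} \label{thickfreeze}
There is a $C(n)$ such that for all sufficiently large $q$ and sufficiently
small $\epsilon$, every chain satisfies
$\sup_{\cC_b}\theta\le C(n)\inf_{\cC_a}\theta$.
\end{lemma}
\begin{proof}
Suppose not. Then there are chains with $q_i\to\infty$ and $\epsilon_i\to0$ along
which the ratio tends to infinity. As $\theta<1$, the initial thickness tends to
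zero. By (\ref{harnack}), we can shorten the chains so that the ratio still tends
to infinity while $\theta\to0$ uniformly on them. We may assume that the rank
$k$, which is constant along a chain, is independent of $i$. Let $u$ run from
$r_0$ to $r_1$ along the $i$-th chain. After changing $r_0$ by a bounded factor,
$r_1/r_0$ is a power of $4$. Below, $C$ denotes constants that are independent
of $i$ and of $r\in[r_0,r_1]$.

Every limit based in the chains is round of rank $k$, and has dimension at most
two by Lemma \ref{dim}. As $\fg$ is abelian and contains $V$, the identity
component of $G$ is $G^0=T\times V$ for a torus $T\subset SO(k)$. From
$k-\dim T\le2$ and $\dim T\le k/2$, we get $(k,\dim T)=(3,1)$ or $(4,2)$. Then
$\R^k/T$ is a plane sector, of angle $\Theta=\pi$ or $\Theta=\pi/2$ respectively.
Each side of the sector is fixed by a circle subgroup of $T$, and these circles
generate $T$. The limit $X$ is the punctured sector or its quotient by the
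reflection.

\emph{Step 1: a finite cover.}
Take a limit at the outer end $u=r_1$, with group $G$. Cover this level set by
finitely many charts. Each transition map is close to an element of $G$, and the
classes of these elements in the finite group $G/G^0$ form a cocycle. It defines
a connected cover of fixed degree whose limit has the group $G^0$. The cover
extends over the product neighborhood of the chain. We now work in this cover.
This changes $\theta$ by a bounded factor, and replaces each limit group by a
subgroup of finite index. The $\hd$-diameter of a level set of $u$ is always
$\Theta+o(1)$ or $\Theta/2+o(1)$, and the first holds at the outer end. By
continuity it holds throughout. So every limit is the full punctured sector.

\emph{Step 2: a fibration.}
At each scale, transplant the polar angle $\vartheta$ of the sector. It is
determined up to $o(1)$ and the reflection $\vartheta\mapsto\Theta-\vartheta$.
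Choose the reflections consistently from one scale to the next and apply $\cS$,
to get a function $\vartheta_i$. In every limit, $(u,\vartheta_i)$ converges in
$C^2$ to $(\cS\rho,\cS\vartheta)$. As $\sigma$ is small, this is close to
$(\rho,\vartheta)$, and is $C^1$-close away from the sides. Hence
$(u,\vartheta_i)$ makes
\[
\Omega_i=\{r_0/10\le u\le10r_1,\ \ 1/100\le\vartheta_i\le\Theta-1/100\}
\]
a fiber bundle over a rectangle. Let $F_r$ be the fiber over $(r,\Theta/2)$. Its
second fundamental form is at most $C/r$. Horizontal lifting identifies
$\Omega_i\cap\{r/10\le u\le10r\}$ with the product of $F_r$ and a square of side
$r$, by a uniformly bi-Lipschitz map. Any two points of $F_r$ are joined in
$\Omega_i$ by a path of length $o(r)$. So $F_r$ is connected, with intrinsic
diameter $r\,\tau(r)$, where $\tau(r)=o(1)$.

Such a product is covered by $C\tau^{-2}$ sets of diameter $Cr\tau$. It also has
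a $1$-Lipschitz map onto a box with sides $r$, $r$ and $r\tau$. Therefore
$\theta$ is comparable to $\tau(r)$ on $\{u=r\}$, and so
\begin{equation} \label{ratio}
\tau(r_1)/\tau(r_0)\to\infty.
\end{equation}

\emph{Step 3: meridians.}
Take a chart centered over a side of the sector, at scale $r$. The preimage of
the side is a piece of a subspace of codimension two. A round circle of radius
$r/50$ linking it projects to a loop in $\Omega_i$. Transition maps are close to
Euclidean motions that preserve the preimage of the side. So nearby charts give
homologous loops, up to sign. Moving along the two sides, we obtain classes
$\mu_1,\mu_2\in H_1(\Omega_i)$ that do not depend on $r$.

For $\omega\in H^1(\Omega_i;\R)$, put
$\per(\omega)=|\omega(\mu_1)|+|\omega(\mu_2)|$. Let $|\omega|_r$ be $r$ times the
infimum of the sup norms of the closed forms on $F_r$ that represent $\omega$.
The meridians are homotopic to loops in $F_r$ of length at most $Cr$, so
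\begin{equation} \label{per}
\per(\omega)\le C|\omega|_r.
\end{equation}

\emph{Step 4: a recursion.}
We claim that there is an absolute constant $C_0$ such that for large $i$, all
$\omega$ and all $r\in[r_0,r_1/4]$,
\begin{equation} \label{rec}
|\omega|_r\le\tfrac12|\omega|_{4r}+C_0\per(\omega).
\end{equation}
It is enough to check this along a subsequence of an arbitrary sequence of scales
and nonzero classes $\omega_i$. Normalize so that $r=1$ and $|\omega_i|_4=1$.
Choose a representative on $F_4$ of norm $1/4+o(1)$. Extend it by the product
structure to a uniformly bounded closed form. In charts, its primitives
subconverge uniformly to Lipschitz functions $h$ such that $h\circ\gamma-h$ is
locally constant for $\gamma\in G^0$. Hence the restriction of $dh$ to the
$G^0$-orbits is
\[
\sum_a c_a\,d\phi_a+\ell,
\]
where the $\phi_a$ are the rotation angles of $T$, the $c_a$ are constants, and
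$\ell\in V^*$. Integrating around the meridians gives
$2\pi|c_a|\le\lim\per(\omega_i)$. Along the limit of $F_4$ the function $h$ is
$1/4$-Lipschitz, so $|\ell|\le1/4$.

Applying $\cS$ to the local primitives changes our forms by exact forms, and
makes them converge uniformly to $d\cS h$. As $\cS$ commutes with $G$ and with
the addition of constants, $d\cS h$ and $dh$ have the same restriction to the
orbits. Restricting to $F_1$, we get
$|\omega_i|_1\le1/4+C_0\per(\omega_i)+o(1)$. This proves the claim.

Since $\per(\omega)$ does not depend on the scale, we can iterate (\ref{rec}).
With (\ref{per}), this gives
\begin{equation} \label{iter}
|\omega|_{r_0}\le|\omega|_{r_1}+2C_0\per(\omega)\le C|\omega|_{r_1}.
\end{equation}

\emph{Step 5: an integral class.}
Rescale $F_{r_1}$ to have diameter one. Its curvature and second fundamental form
then tend to zero. At the outer end the limit group is $G^0$, which acts freely
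over the interior of the sector. So the holonomy of loops in $F_{r_1}$ of bounded
rescaled length tends to the identity. Hence the rescaled fibers subconverge to
the quotient of $\R^{n-2}$ by a closed group of translations, which is a flat
torus of diameter one. By Fukaya's fibration theorem \cite{Fukaya87a}, for large
$i$ they fiber over this torus by almost Riemannian submersions with connected
fibers. Pulling back a fixed nonzero integral class, we get a nonzero integral
class $\omega\in H^1(\Omega_i;\R)$ with $|\omega|_{r_1}\le C/\tau(r_1)$.

The fundamental group of $F_{r_0}$ is generated by loops of length at most
$3r_0\tau(r_0)$. On one of them, $\omega$ takes a nonzero integer value. By
(\ref{iter}),
\[
1\le3\tau(r_0)\,|\omega|_{r_0}\le C\,\tau(r_0)/\tau(r_1).
\]
This contradicts (\ref{ratio}).
\end{proof}

We now complete the proof of Theorem \ref{thm1}. Fix $q$ large enough for
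(\ref{dich}) and Lemma \ref{thickfreeze}. For a neck $\cC$, let $\cC^\circ$ be the
first neck of the maximal chain that contains it. We have $p\ge1/200$ on blocks.
So by Lemmas \ref{packfreeze} and \ref{thickfreeze}, given $\beta\in(0,1)$ we can
take $\alpha$ and then $\epsilon$ so small that for every neck,
\begin{equation} \label{freeze}
\max\big(P(\cC),P(\cC^+)\big)\le(1+\beta)\,P(\cC^\circ).
\end{equation}
We also arrange that Lemma \ref{step} applies, with $C(n)\alpha\le\beta$ in
(\ref{step1}).

Let $U$ be the set of points within $\hd$-distance $2q$ of a $q$-lossy point. A
block adjacent to a neck has no thinning points. By (\ref{dich}), if it lies in
$\{\rho\ge1\}$ and is not a neck then it has no $q$-quiet points. Consequently\\
1. If $\cC$ is a neck and $\cC^+$ is not, then $\cC^+\subset U$.\\
2. The first neck of a maximal chain lies in $A_0$ or in $U$.

Let $\Lambda_j$ be a maximal $\frac12$-separated set of $q$-lossy points in
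$A_j$. For $j\ge0$, let $Z_j$ be the complement of the necks in $A_j$. Put
\[
L_j=\sum_{x\in\Lambda_j}w(x),\qquad
Q_j=P(Z_j)+\sum_{\text{necks }\cC\subset A_j}P(\cC^\circ).
\]
Both sums are finite, as $A_j$ is bounded. By additivity,
\[
Q_{j+1}=P(Z_j^+)+\sum_{\cC^+\text{ a neck}}P(\cC^\circ)
+\sum_{\cC^+\text{ not a neck}}P(\cC^+),
\]
where $\cC$ runs over the necks in $A_j$. Apply (\ref{step1}) to $Z_j$ and
$\Lambda_j$. A point of $Z_j'$ is not thinning, so either it is not $q$-quiet or
it lies in the first neck of a maximal chain. Thus $Z_j'\subset U$. In the last
sum use $P(\cC^+)\le P(\cC^\circ)+\beta P(\cC^+)$, which follows from
(\ref{freeze}). We obtain
\begin{equation} \label{main}
Q_{j+1}\le Q_j-\frac{L_j}{2q}+\beta\,P(U\cap A_{j+1}).
\end{equation}

There are two bounds for the error term:
\begin{equation} \label{err}
P(U\cap A_j)\le C_q\sum_{|j'-j|\le3q}L_{j'}
\qquad\text{and}\qquad P(U\cap A_j)\le2Q_j.
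\end{equation}
The first follows from (\ref{harnack}) and volume comparison, with $C_q$
independent of $\alpha$ and $\beta$. The second follows from (\ref{freeze}). Sum
(\ref{main}) over $0\le j<J$. Use the second bound for the last $3q+1$ error
terms, and the first bound for the others. If $\beta$ is small in terms of $q$,
the result is
\[
Q_J+\frac1{4q}\sum_{0\le j<J}L_j\ \le\
Q_0+\sum_{-3q\le j<0}L_j+\frac12\max_{0\le j\le J}Q_j.
\]
Hence the $Q_j$ are bounded and $\sum_{j\ge0}L_j<\infty$. This fixes all of the
parameters in terms of $n$. By (\ref{harnack}), we conclude that
\begin{equation} \label{Uthin}
\theta(x)\to0\quad\text{as }x\to\infty\text{ in }U.
\end{equation}

Fix $c>0$, and let $x$ be a distant point with $\theta(x)\ge c$. Let $y$ be the
first of the points $x,\Psi x,\Psi^2x,\ldots$ that is not thinning. As
$\theta<1$, it is reached in at most $\log_2(1/c)$ steps. So $y$ is also distant,
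and $\theta(y)\ge c$. By (\ref{Uthin}) and (\ref{dich}), $y$ is $q$-quiet and
round. There are no thinning points near a round point, so $y=x$. Thus $x$ lies
in a neck $\cC$.

By Lemma \ref{thickfreeze}, $\theta\ge c/C(n)$ on $\cC^\circ$. Since $\cC^\circ$
lies in $A_0$ or in $U$, (\ref{Uthin}) leaves only finitely many possibilities
for it. So outside a compact set, $\{\theta\ge c\}$ is contained in finitely many
maximal chains. Discard those that meet it in a bounded set. The remaining ones
are infinite, and by (\ref{collar}) they define tame thick ends. Every thick end
arises in this way for some $c$. This proves Theorem \ref{thm1}. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that $M=N\times N'$ has $A(M)<\epsilon(n)$. Consider slices
$N_i=N\times\{y_i\}$ that go to infinity. Their fundamental groups inject into
$\pi_1(M)$. As $\pi_1(N)$ is not amenable \cite{Gromov}, no $N_i$ lies in the
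collar of a thick end. So by Theorem \ref{thm1}, $\sup_{N_i}\theta\to0$.

If every $R$-ball in a compact metric space has $\cH^3_\infty$ at most a small
universal multiple of $R^3$, then the space maps to a $2$-complex with fibers of
diameter at most $R$ \cite{LLNR,Papasoglu}. Hence $N_i$ has an open cover of
multiplicity at most three by connected sets of $\hd$-diameter $o(1)$. By the
Margulis lemma, for large $i$ the fundamental groups of these sets have virtually
nilpotent images in $\pi_1(M)$, and hence in $\pi_1(N_i)$. A closed manifold with
an amenable open cover, of multiplicity at most its dimension, has simplicial
volume zero \cite[Section 3.1]{Gromov}. This is a contradiction.
\end{proof}

\section{Proof of Theorem 2} \label{pf2}

If $A(M)=0$ then for every $\epsilon$, rescaling by a power of $\lambda$ makes
$M$ an $\epsilon$-manifold. Such a rescaling does not affect which points are
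round or $q$-quiet. So the argument of Section \ref{pf1} applies with every large
$q$. It shows that a collar $\mathcal E$ of a thick end coincides, outside a
compact set depending on $q$, with an infinite chain for that $q$.

By Lemmas \ref{quiet} and \ref{rigid}, every limit based at points going to
infinity in $\mathcal E$ is round. Hence every sequence $r_i\to\infty$ has a
subsequence along which $(\mathcal E,r_i^{-1}d)$ converges to a cone $\R^k/H$. To
see that the convergence includes the vertex, note that a path from $x$ to $y$
which passes within $o(r_i)$ of $\star$ has length at least
$\rho(x)+\rho(y)-o(r_i)$. So such paths do not shorten distances in the cone. The
identity component of $H$ is abelian by (\ref{alg}).

The set of cones that arise is the limit set of a continuous precompact path in
the pointed Gromov--Hausdorff space. So it is connected. It is also countable, as
in the proof of Lemma \ref{packfreeze}. Therefore it is a single point.

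Now let $Y_0$ be a component of $Y-o$ of dimension at least three, and let
$x_i\in M$ converge to a point of $Y_0$. With its length metric, $Y_0$ is the
limit $X$ of the corresponding test sequence. By Lemma \ref{dim}, $\theta(x_i)$
is bounded away from zero. By Theorem \ref{thm1}, a subsequence of the $x_i$ lies
in the collar $\mathcal E$ of one thick end. So the closure of $Y_0$ is the
tangent cone of that end, with vertex $o$.

If $M-\mathcal E$ is unbounded then it contains points with $\rho=r_i$. Every path
from such a point to $\mathcal E$ passes through the compact set
$\partial\mathcal E$. So these points subconverge to a point in another component
of $Y-o$. Thus if $Y-o$ is connected then $M-\mathcal E$ is bounded, and the last
assertion of the theorem follows. \qed

\section{Proof of Theorem 3} \label{pf3}

We may assume that $\delta<1$ and that $M$ is an $\epsilon$-manifold. By Theorem
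\ref{thm1}, we may also assume that its end is thin. Put $s=3+\delta/2$ and
\[
v(x)=\rho(x)^{-s}\vol B(x,\rho(x)/10).
\]
By (\ref{lip}), $\Psi^j$ maps a $1/10$-separated subset of $A_j$ bijectively to a
$\lambda^{-2\epsilon j}/10$-separated subset of $A_0$. So $A_j$ is covered by
$O(\lambda^{2n\epsilon j})$ balls $B(x,\rho(x)/10)$ with $x\in A_j$. If
$4n\epsilon<\delta$ then (\ref{growth}) implies that $v$ is unbounded on
$\{\rho\ge1\}$.

Call a point $x$ with $\rho(x)\ge1$ \emph{good} if it is round, $v(\Psi x)<v(x)$,
and the block following that of $x$ contains a point $x'$ with $v(x')>v(x)$.
Otherwise call it \emph{bad}.

\begin{lemma} \label{bad}
If $\epsilon$ is small in terms of $n$ and $\delta$, and $\theta\to0$ at
infinity, then $v$ is bounded on the set of bad points.
\end{lemma}
\begin{proof}
If not, there is a test sequence of bad points $x_i$, with $\rho(x_i)\to\infty$
and $\theta(x_i)\to0$, such that
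\begin{equation} \label{record}
v(y)\le2v(x_i)\quad\text{for all bad $y$ with }\rho(y)\le\rho(x_i).
\end{equation}
After rescaling we get a limit $X$ of dimension at most two. The functions
$v/v(x_i)$ converge to a multiple $v_\infty$ of
$\rho(y)^{-s}\,\nu(B(y,\rho(y)/10))$.

If $X$ is round of rank four then by (\ref{weil}), $v_\infty$ is homogeneous of
degree $4-s>0$. Then $x_i$ is good for large $i$. So this case does not occur.

For a radial curve $c:(0,t_0]\to\tX$, put $b=\lim_{t\to0}D(c(t))$. We claim that
$\dim\fg\cdot b\ge n-3$ for some $c$. As $\dim\fg\ge n-2$, (\ref{alg}) gives
$l\le2$. The stabilizer of $b$ in $\fg$ consists of rotations of those coordinates
$z_a$ that vanish at $b$. So $\dim\fg\cdot b\le n-4$ forces $l=2$,
$\fg=\ft^2\oplus W$ and $b\in W$. Radial curves are orthogonal to the orbits. If
this held for all $c$, we would have $\rho=d(D(\cdot),W)$, and $X$ would be round
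of rank four. This proves the claim.

Fix such a $c$, and let $G_t$ be the set of $\gamma\in G$ with
$d(\gamma c(t),c(t))<t/5$. By (\ref{lip}), $G_t$ is contained in the precompact set
$G_{t_0}$. Each element of $G_t$ moves $b$ by less than $3t$. The map
$\gamma\mapsto\gamma b$ has constant rank at least $n-3$, so $G_t$ has Haar measure
$O(t^{n-3})$. Apply (\ref{weil}) to the characteristic function of $B(c(t),t/10)$.
It shows that the image of this ball in $X$ has $\nu$-measure at least a constant
times $t^3$. Hence $v_\infty(c(t))\to\infty$ as $t\to0$.

We can therefore find $t<\min(t_0,1)$ with
$v_\infty(c(t/\lambda))>v_\infty(c(t))>2$. Let $y_i$ converge to the image of
$c(t)$. As $c(t)$ is an interior point of $c$, the points $\Psi y_i$ converge to
the image of $c(t/\lambda)$. So for large $i$ the point $y_i$ is bad and
$v(y_i)>2v(x_i)$. This contradicts (\ref{record}).
\end{proof}

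Choose $x$ with $\rho(x)\ge1$ and with $v(x)$ larger than the bound in Lemma
\ref{bad}. Then $x$ is good. The point $x'$ has a still larger value of $v$, so it
is good too. Continuing, we get an infinite sequence of consecutive blocks that
contain round points. By (\ref{collar}), the end of $M$ is tame. \qed

\section{Proof of Theorem 4} \label{pf4}

It is enough to treat $n=4$, as we can then multiply by a flat torus. The
construction rests on the fact that a flat manifold with cubic volume growth can
contain a large region that looks like $\R^2\times T^2$.

We first build an asymptotically flat surface with infinitely many Euclidean
ends, in the manner of Abresch \cite{Abresch} and of the example in
\cite[Section 4]{Lott} suggested by Kleiner. The flat metric
$|z|^4|z-1|^{-4}|dz|^2$ has a cone point of angle $6\pi$ at $0$. It has two ends,
at $1$ and $\infty$, on each of which it has the form
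$|1+O(\zeta^{-1})|^2|d\zeta|^2$. Cutting off the error term at a large radius $R$
makes these ends exactly Euclidean, at the cost of curvature $O(R^{-3})$.

Given a Euclidean end, change its metric to
$dr^2+\chi(\log r)^2r^2d\vartheta^2$, where $\chi$ increases slowly from $1$ to
$3$. Then $r^2|K|=|\chi'+\chi''|/\chi$ is as small as we like. Once $\chi=3$,
truncate the end and attach a large rescaling of the above surface, with a
neighborhood of its cone point removed. This replaces one Euclidean end by two.
Start with $\R^2$ and repeat the operation, at the $j$-th stage leaving one new
end $e_j$ alone and continuing with the other. Make the modifications far enough
out and slowly enough that $\rho^2|K|\le1/j$ at the $j$-th stage. Call the
resulting surface $S$.

Next, let $\mathsf R$ be the rotation of $\R^3$ about the vertical axis through
the angle $2\pi\varphi$, where $\varphi$ is the golden ratio. Let $Y_\ell$ be the
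quotient of $(\R^3\times\R,\ |dy|^2+\ell^2dt^2)$ by
$(y,t)\mapsto(\mathsf Ry,t+1)$. In $Y_{1/R}$, the points at height zero and at
distance $R$ from the axis form a flat torus $T_R$, with lattice
\[
\big\{\big(2\pi R(b\varphi-a),\ b/R\big):a,b\in{\mathbb Z}\big\}.
\]
Its area is $2\pi$. Its systole is bounded below for $R\ge1$, because
$|b|\,|b\varphi-a|$ is bounded below for $b\ne0$. So along some sequence
$R\to\infty$, the tori $T_R$ converge to a flat torus $T$. Along this sequence
$Y_{1/R}$, based on $T_R$, converges smoothly to $\R^2\times T$.

Consider $S\times T$. Choose $a_j$ so that $e_j$ is Euclidean beyond radius $a_j$.
Truncate $e_j\times T$ at radius $2a_j$, and attach the complement of the
$a_j$-neighborhood of $T_{R_j}$ in $Y_{1/R_j}$. Interpolate between the two
metrics on the overlap. If $R_j$ is far enough along the sequence then
$\rho^2|K|\le1/j$ and $\rho\le R_j$ on the overlap.

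On the new end, replace the constant $\ell$ by a slowly increasing function of
$\log|y|$. Let it equal $1/R_j$ for $|y|\le10R_j$ and $1$ for $|y|\ge s_j$, where
$s_j$ is large. Between these radii, $\rho\le3|y|$ and the curvature is bounded by
$|\Hess\ell|/\ell$. So we can again arrange that $\rho^2|K|\le1/j$. Beyond
$|y|=s_j$, the $j$-th end now agrees with $Y_1$.

Finally, take one more copy of $Y_1$. In the upper half of $\R^3$, choose balls of
radii $2s_j$ that are centered on the axis and have mutual distances at least one.
Remove the part of $Y_1$ over the $j$-th ball, and attach in its place the $j$-th
end above, truncated at $|y|=2s_j$. Vertical translations commute with
$\mathsf R$, so these gluings are isometric. Let $M$ be the resulting complete
manifold.

The last step creates no curvature, and our upper bounds for $\rho$ on the curved
regions remain valid. So $A(M)=0$. The manifold $M$ consists of two one-ended
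pieces, coming from $S\times T$ and from $Y_1$, joined by infinitely many compact
connections that go to infinity in both. Hence it has one end and infinite first
Betti number. It contains the part of $Y_1$ over the lower half-space, so its
volume growth is at least cubic. \qed
\\ \\
{\bf Remark :} The end of $M$ is not tame, so it is thin by Theorem \ref{thm1}.
Indeed, the tangent cone at infinity of $Y_1$ is a half-plane. The gluings show
that a long round region can be created and destroyed arbitrarily far out.
Theorem \ref{thm1} says that this can only happen at a thickness that tends to
zero.

\end{document}
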